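\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\newcommand{\step}[1]{\smallskip\noindent\underline{\textit{Step-#1}}:}

\title{Subalgebras, subgroups and contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

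\begin{document}

\begin{abstract}
We study the $\Gamma$-invariant $C^*$-subalgebras of $C(G/P)\rtimes_r\Gamma$, where $\Gamma$ is an irreducible lattice in a semisimple group $G$ of higher rank. We prove that each non-zero one contains a crossed product $C(G/Q)\rtimes_r\Lambda$, with $Q$ parabolic and $\Lambda\triangleleft\Gamma$, which accounts for all of its Fourier coefficients. Up to a question of norm approximation, this is the $C^*$-algebraic form of a conjecture of Amrutam and Hartman, and it gives a non-commutative version of Dani's factor theorem for all these lattices. We settle the approximation question when $Q$ has the approximation property, and inside $C_r^*(\Gamma)$. In particular, every non-zero invariant $C^*$-subalgebra of $C_r^*(\Gamma)$ comes from a normal subgroup, and the inclusion $C^*_r(\Gamma)\subset C(G/P)\rtimes_r\Gamma$ remembers the rank of $G$.
\end{abstract}

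\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Contraction by singular elements is the mechanism behind the factor theorem of Margulis \cite{Mar91}, which says that every measurable quotient of the action of a higher rank lattice $\Gamma<G$ on $G/P$ is a flag space $G/Q$. Dani \cite{Dan84} proved the same for continuous quotients. The factor theorem and the Normal Subgroup Theorem both have von Neumann algebraic extensions. The algebras between $L(\Gamma)$ and $L^\infty(G/P)\rtimes\Gamma$ were determined by Boutonnet and Houdayer \cite{BH23}, and the $\Gamma$-invariant subalgebras of $L(\Gamma)$ by Kalantar and Panagopoulos \cite{KP23} when $G$ has no rank one factor. Amrutam and Hartman \cite{AH24} conjectured a common generalization: every $\Gamma$-invariant von Neumann subalgebra of $L^\infty(G/P)\rtimes\Gamma$ should be $L^\infty(G/Q)\rtimes\Lambda$ for some $\Lambda\triangleleft\Gamma$. Zhou \cite{Zho26} proved this for the subalgebras that meet $L^\infty(G/P)$ or $L(\Gamma)$ non-trivially.

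This paper treats the same problem for $C^*$-algebras. It does not reduce to the von Neumann problem: the weak closure of a $C^*$-algebra does not tell us whether the algebra contains a single non-constant function, or a single non-trivial group element. Accordingly, the conclusion reached in \cite{KP23,AH24} about the non-trivial invariant $C^*$-subalgebras of $C_r^*(\Gamma)$ is only that they are co-amenable.

Throughout, $G=G_1\times\dots\times G_d$ with $d\ge1$. Each $G_i$ is the quotient of $\mathbf G_i(k_i)$ by its center, where $k_i$ is a local field of characteristic zero and $\mathbf G_i$ is a connected, simply connected, almost $k_i$-simple, $k_i$-isotropic algebraic group. We assume that
\[\rank(G):=\sum_i\rank_{k_i}(\mathbf G_i)\ge 2.\]
A lattice $\Gamma<G$ whose image in every $G/G_i$ is dense is called a \emph{higher rank lattice}. This covers all irreducible lattices in connected semisimple Lie groups with trivial center, no compact factor and real rank at least two. Rank one factors are allowed.

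Let $P<G$ be a minimal parabolic subgroup. The group $\Gamma$ acts on $C(G/P)\rtimes_r\Gamma$ by conjugation. We write $\E$ for the canonical conditional expectation onto $C(G/P)$, and $\widehat b(s)=\E(b\lambda(s)^*)$ for the Fourier coefficients of an element $b$. For $P\le Q\le G$ and $\Lambda\triangleleft\Gamma$, let $\F(Q,\Lambda)$ be the set of $b\in C(G/P)\rtimes_r\Gamma$ such that
\[\widehat b(s)\in C(G/Q)\ \text{ for } s\in\Lambda,\qquad \widehat b(s)=0\ \text{ for } s\notin\Lambda .\]

\begin{theorem}\label{main}
Let $\Gamma<G$ be a higher rank lattice, and let $\A$ be a non-zero $\Gamma$-invariant $C^*$-subalgebra of $C(G/P)\rtimes_r\Gamma$. There are a unique parabolic subgroup $P\le Q\le G$ and a unique normal subgroup $\Lambda\triangleleft\Gamma$ such that
\[C(G/Q)\rtimes_r\Lambda\ \subset\ \A\ \subset\ \F(Q,\Lambda).\]
If $\Lambda\ne\{e\}$, then $\A$ is simple.
\end{theorem}

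Thus $\A$ contains every term $\widehat a(s)\lambda(s)$ of the Fourier series of each of its elements, and the closed span of these terms is $C(G/Q)\rtimes_r\Lambda$. What is left is whether an element of $\A$ lies in that closed span. This would be automatic if $\Gamma$ had the approximation property (AP) of Haagerup and Kraus, see \cite[Proposition~3.4]{Suz17}, but $\mathrm{SL}_3(\mathbb Z)$ does not have it \cite{LdlS11}. We show that the AP is needed only for $Q$.

Recall that $\Gamma$ has Roe's invariant translation approximation property (ITAP) if its uniform Roe algebra satisfies $C_u^*(\Gamma)\cap L(\Gamma)=C_r^*(\Gamma)$.

\begin{theorem}\label{equality}
In Theorem~\ref{main}, the equality $\A=C(G/Q)\rtimes_r\Lambda$ holds in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\A\subset C_r^*(\Gamma)$. That is, every non-zero $\Gamma$-invariant $C^*$-subalgebra of $C_r^*(\Gamma)$ is $C_r^*(\Lambda)$ for a normal subgroup $\Lambda$.
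\item $Q$ has the AP. This applies to every $\A$ if all the $G_i$ have rank one, and to every $\A$ with $\E(\A)\neq\CC$ if $\rank(G)=2$.
\end{enumerate}
If $\rank(G)=2$, the equality holds for every $\A$ if and only if $\Gamma$ has the ITAP.
\end{theorem}

The closest earlier result is due to Houdayer and Le Bars \cite{HLB26}. They classified the $C^*$-algebras between $C_r^*(\Gamma)$ and $C(G/P)\rtimes_r\Gamma$ when all the factors of $G$ have rank one. Their theorem also covers products of trees, which we do not treat. Its proof uses the product structure of $G/P$ and the AP of $\Gamma$. Theorem~\ref{main} applies to lattices in simple groups, and $\A$ is not assumed to contain $C_r^*(\Gamma)$.

Houdayer and Le Bars also showed that an exact classification would force $\Gamma$ to have the ITAP. We do not decide whether $\mathrm{SL}_3(\mathbb Z)$ has the ITAP, and so we do not prove the equality in Theorem~\ref{main} in full generality.

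The conclusion of Theorem~\ref{equality}(i) is the $C^*$-ISR property of Amrutam and Jiang \cite{AJ25}. It was proved for $\mathrm{PSL}_n(\mathbb Z)$ by Amrutam \cite{Amr26}. Amrutam, Klisse and Pagliero \cite{AKP26} extended it to inner $C^*$-selfless groups, which include the lattices in $\mathrm{PSL}_n(\mathbb R)$. Such groups satisfy no mixed identity. This excludes, for example, $\mathrm{PSp}_4(\mathbb Z)$, in which every transvection commutes with its conjugate by the involution $I_2\oplus(-I_2)$.

The next two consequences hold with no approximation hypothesis. The first was known for products of rank one groups \cite{HLB26}, and is the $C^*$-analogue of the rank recovery in \cite{BH23}. The second says that $C(G/P)\rtimes_r\Gamma$ is a minimal ambient nuclear $C^*$-algebra of $C_r^*(\Gamma)$ in the sense of Suzuki \cite{Suz17b}.

\begin{cor}\label{rank}
Let $\Gamma<G$ be a higher rank lattice. Among the $C^*$-algebras $\A$ with $C_r^*(\Gamma)\subset\A\subsetneq C(G/P)\rtimes_r\Gamma$, exactly $\rank(G)$ are maximal, and none is nuclear.
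\end{cor}

The proof of Theorem~\ref{main} has two halves. In Section~\ref{sec:contraction} we find $Q$. Following Margulis \cite[Chapter~IV]{Mar91}, we use lattice elements that shadow the powers of a singular element of $G$. They contract only an open dense part of $G/P$, so conjugation by them does not converge in norm. However, in any given representation of the crossed product, almost every translate of the exceptional set is negligible. This gives weak limits, which the Hahn--Banach theorem turns into elements of $\A$. The argument replaces the Powers averaging used in \cite{HLB26}.

In Section~\ref{sec:correspondence} we find $\Lambda$. We show that a group element occurring in the Fourier series of an element of $\A$ cannot act on $\A$ in a properly outer way. The theorems of Olesen--Pedersen and Kishimoto then show that it belongs to $\A$. Neither half uses Dani's theorem or the non-commutative Nevo--Zimmer theorem.

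\section{Preliminaries}

\subsection*{Semisimple groups}
Put $X=G/P$, a compact metrizable space. Let $\Delta$ be the disjoint union of the sets of simple relative roots of the $\mathbf G_i$, so that $|\Delta|=\rank(G)$. Null sets in $G$ refer to the Haar measure. We use the following standard facts, for which see \cite[Chapters~I and~II]{Mar91}.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} The group $G$ is unimodular, and $G=KP$ for a compact subgroup $K$. Each $G_i$ is non-discrete and simple as an abstract group. By a \emph{polynomial} on $G_i$, or on $G_i\times G_i$, we mean a polynomial in the matrix entries of the adjoint representation. A polynomial that does not vanish identically vanishes only on a null set.
\item\label{G2} The subgroups of $G$ containing $P$ are the parabolic subgroups $P_\theta$, $\theta\subset\Delta$, with $P_\emptyset=P$ and $P_\Delta=G$. We write $\alpha$ for $\{\alpha\}$ in subscripts. The group $P_\theta$ is generated by $P$ and the $P_\alpha$ with $\alpha\in\theta$. The space $P_\alpha/P$ has no isolated points, and $P_\alpha$ acts on it $2$-transitively.
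\item\label{G3} Let $U_\theta$ be the unipotent radical of $P_\theta$, and $U_\theta^-$ that of the opposite parabolic subgroup. Multiplication maps $U_\theta^-\times P_\theta$ homeomorphically onto an open conull subset of $G$.
\item\label{G4} Fix $c_i\in k_i$ with $|c_i|>1$. Choose a cocharacter $\chi_i$ of the maximal split torus of $\mathbf G_i$ which pairs to zero with the simple roots of $\mathbf G_i$ in $\theta$, and positively with its other simple roots. The element $t_\theta=(\chi_i(c_i))_i\in G$ fixes $P_\theta/P$ pointwise, and $t_\theta^m y t_\theta^{-m}\to e$ as $m\to+\infty$, locally uniformly in $y\in U_\theta^-$. The inverse of $t_\theta$ contracts $U_\theta$ in the same way.
\end{enumerate}
Put $F_\theta=P_\theta/P$ and $\Omega_\theta=U_\theta^-F_\theta$. By \ref{G3}, $\Omega_\theta$ is open in $X$, and
\[r_\theta:\Omega_\theta\to F_\theta,\qquad r_\theta(yx)=x\quad (y\in U^-_\theta,\ x\in F_\theta),\]
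is a continuous retraction. Moreover,
\begin{equation}\label{conull}
\text{for every } x\in X,\quad hx\in\Omega_\theta\ \text{ for almost every } h\in G.
\end{equation}
By \ref{G4}, $t_\theta^m\to r_\theta$ locally uniformly on $\Omega_\theta$.

The translates $gF_\theta$ are the fibers of the map $X\to G/P_\theta$. We call $gF_\alpha$ an \emph{$\alpha$-panel}. By \ref{G2}, $G$ is transitive on the ordered pairs of distinct points lying in a common $\alpha$-panel. Also by \ref{G2}, the classes of any $G$-invariant equivalence relation on $X$ are the fibers of $X\to G/P_\theta$ for some $\theta$.

\subsection*{Lattices}
A higher rank lattice is finitely generated \cite[Section~IX.3]{Mar91}, and its non-trivial normal subgroups have finite index \cite[Section~IV.4]{Mar91}. A finite index subgroup is again a higher rank lattice, since $G/G_i$ has no proper subgroup of finite index.

\begin{definition}
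Let $\theta\subsetneq\Delta$ and $g,h\in G$. A \emph{$(\theta,g,h)$-contraction} is a sequence $\gamma_n=g_nt_\theta^{m_n}h_n$ of elements of $\Gamma$ with $g_n\to g$, $h_n\to h$ and $m_n\to+\infty$.
\end{definition}

Any such sequence satisfies
\begin{equation}\label{limit}
\gamma_nx\to g\,r_\theta(hx)\quad\text{locally uniformly for } x\in h^{-1}\Omega_\theta .
\end{equation}

\begin{lemma}\label{lattice}
Let $\Gamma<G$ be a higher rank lattice and $\theta\subsetneq\Delta$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Each projection $\Gamma\to G_i$ is injective.
\item For almost every $g\in G$, we have $sgF_\theta\cap gF_\theta=\emptyset$ for all $s\in\Gamma\setminus\{e\}$.
\item A $(\theta,g,h)$-contraction exists for all $g,h\in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The kernel is a discrete subgroup of $\prod_{j\ne i}G_j$. It is normalized by the dense image of $\Gamma$, hence normal, and hence trivial by \ref{G1}.

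(ii) Choose $i$ with $G_i\not\subset P_\theta$. Let $s\ne e$, and let $s_i\ne e$ be its image in $G_i$. The set $\{g\in G_i: g^{-1}s_ig\in P_\theta\}$ is defined by polynomial equations. It is not all of $G_i$, because $G_i$ is simple, so it is null. Therefore $sgP_\theta\neq gP_\theta$ for almost every $g\in G$. The claim follows since $\Gamma$ is countable.

(iii) By Mautner's lemma, a $t_\theta$-invariant function in $L^2(G/\Gamma)$ is invariant under $U_\theta$ and $U_\theta^-$. These generate a non-trivial normal subgroup of $G$, which contains some $G_i$. As $\Gamma$ is dense in $G/G_i$, the function is constant. So $t_\theta$ is ergodic on $G/\Gamma$. Given neighborhoods $O_1$ of $g$ and $O_2$ of $h$, there are thus arbitrarily large $m$ with $t_\theta^mO_2\Gamma\cap O_1^{-1}\Gamma\ne\emptyset$. For these $m$, the set $O_1t_\theta^mO_2$ meets $\Gamma$.
\end{proof}

\subsection*{Reduced crossed products}
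We refer to \cite[Chapter~4]{BO08}. Put $\B=C(X)\rtimes_r\Gamma$ and $s.b=\lambda(s)b\lambda(s)^*$, so that $s.f=f\circ s^{-1}$ for $f\in C(X)$. The elements $f\lambda(s)$, which we call monomials, span a dense subspace of $\B$. The expectation $\E$ is faithful and $\Gamma$-equivariant. Each $x\in X$ gives a representation $\pi_x$ of $\B$ on $\ell^2(\Gamma)$ with
\begin{equation}\label{matrix}
\langle\pi_x(b)\delta_q,\delta_p\rangle=\widehat b(pq^{-1})(px),\qquad p,q\in\Gamma,
\end{equation}
and $\|b\|=\sup_x\|\pi_x(b)\|$. In particular, $b$ is determined by its Fourier coefficients.

For a subgroup $\Lambda\le\Gamma$, deleting the coefficients outside $\Lambda$ defines a conditional expectation of $\B$ onto $C(X)\rtimes_r\Lambda$, which maps $C_r^*(\Gamma)$ onto $C_r^*(\Lambda)$. For a $C^*$-subalgebra $\A\subset\B$ we put
\[\supp(\A)=\{s\in\Gamma:\ \widehat a(s)\ne0\text{ for some }a\in\A\}.\]
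This set is symmetric, and it is invariant under conjugation if $\A$ is $\Gamma$-invariant.

\subsection*{Properly outer automorphisms}
Ideals are always closed and two-sided. A $C^*$-algebra is \emph{prime} if any two non-zero ideals have non-zero intersection. An automorphism $\sigma$ of a unital $C^*$-algebra $\A$ satisfies \emph{Kishimoto's condition} if
\[\inf\{\|ya\sigma(y)\|:\ y\in H_+,\ \|y\|=1\}=0\]
for every $a\in\A$ and every non-zero hereditary $C^*$-subalgebra $H\subset\A$.

\begin{theorem}[Olesen--Pedersen, Kishimoto]\label{OPK}
Let $\sigma$ be an automorphism of a separable unital $C^*$-algebra $\A$ which fails Kishimoto's condition.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a non-zero ideal $J\subset\A$ such that $\sigma(I)=I$ for every ideal $I\subset J$.
\item If $\A$ is simple, then $\sigma$ is inner.
\end{enumerate}
\end{theorem}

Part (ii) is \cite[Lemma~1.1]{Kis81}. As for (i), by \cite[Theorem~6.6]{OP82} the automorphism $\sigma$ is not properly outer; see also \cite[Section~2]{KM18}. This means that $\|\sigma|_J-\Ad w\|<2$ for a non-zero $\sigma$-invariant ideal $J$ and a unitary multiplier $w$ of $J$. By \cite[Theorem~7]{KR67}, $\sigma|_J$ is then implemented by a unitary in $J^{**}$, and so it fixes every ideal of $J$.

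\section{Contractions and the conditional expectation}\label{sec:contraction}

By Lemma~\ref{lattice}(ii), a state on $\B$ which lives over a typical fiber $gF_\theta$ is singular with respect to its $\Gamma$-translates. As in \cite[Proposition~3.1]{AH24}, singularity forces the non-trivial Fourier terms to vanish. The next proposition combines this effect with an average over all contractions. It concerns subspaces rather than subalgebras, which will matter in Section~\ref{sec:correspondence}.

\begin{prop}\label{weaklimit}
Let $\V\subset\B$ be a norm closed $\Gamma$-invariant linear subspace. Let $b\in\V$, $\theta\subsetneq\Delta$, $g\in G$ and $\psi\in C_c(G)$. Then the function
\begin{equation}\label{average}
f_\psi(x)=\int_G\psi(h)\,\E(b)\big(g\,r_\theta(hx)\big)\,dh,\qquad x\in X,
\end{equation}
is continuous and belongs to $\V$.
\end{prop}

\begin{proof}
The integral is defined by \eqref{conull}. For $y\in G$, a change of variable gives
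\begin{equation}\label{translate}
f_\psi(yx)=f_{\psi(\,\cdot\,y^{-1})}(x).
\end{equation}
Since translation is continuous in $L^1(G)$, the function $f_\psi$ is continuous. It also depends on $g$ continuously in norm. We may therefore assume that $g$ is as in Lemma~\ref{lattice}(ii).

Let $\omega\in\B^*$ vanish on $\V$. By the Hahn--Banach theorem, it suffices to show that $\omega(f_\psi)=0$. We do so in three steps.

\step{1} \emph{Choice of the contractions.}
Write $\omega=\langle\pi(\cdot)\xi,\eta\rangle$ for a unital representation $\pi$ of $\B$. Extend $\pi|_{C(X)}$ to the bounded Borel functions by the spectral theorem. The extension is still covariant. Let $\mu$ be the sum of the spectral measures of $\xi$ and $\eta$ on $X$, and let $\nu$ be the complex measure representing $\omega|_{C(X)}$. Then $\nu\ll\mu$. By \eqref{conull} and Fubini's theorem,
\[\mu(X\setminus h^{-1}\Omega_\theta)=0\quad\text{for almost every }h\in G.\]
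Fix such an $h$, and a $(\theta,g,h)$-contraction $(\gamma_n)$.

\step{2} \emph{For every $c\in\B$,}
\begin{equation}\label{step2}
\lim_n\omega(\gamma_n^{-1}.c)=\int_X\E(c)\big(g\,r_\theta(hx)\big)\,d\nu(x).
\end{equation}
All the functionals of $c$ involved have norm at most $\|\omega\|$. So we may assume that $c=f\lambda(s)$, in which case
\[\gamma_n^{-1}.c=(f\circ\gamma_n)\,\lambda(\gamma_n^{-1}s\gamma_n).\]
If $s=e$, then \eqref{step2} follows from \eqref{limit} by dominated convergence.

Let $s\ne e$. Choose a neighborhood $O$ of the compact set $gF_\theta$ with $sO\cap O=\emptyset$. Let $C\subset h^{-1}\Omega_\theta$ be compact. By \eqref{limit}, $\gamma_nC\subset O$ for large $n$. For these $n$ the sets $\gamma_n^{-1}s\gamma_nC$ and $C$ are disjoint, and hence
\[\pi(1_C)\,\pi(\gamma_n^{-1}.c)\,\pi(1_C)=0.\]
By Step-1, we can choose $C$ so that $\pi(1_C)\xi$ and $\pi(1_C)\eta$ are as close as we wish to $\xi$ and $\eta$. Thus $\omega(\gamma_n^{-1}.c)\to0$, as required.

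\step{3} \emph{Conclusion.}
Take $c=b$. Since $\gamma_n^{-1}.b\in\V$, the right side of \eqref{step2} vanishes. This holds for almost every $h$. Multiplying by $\psi(h)$ and integrating, we get $\omega(f_\psi)=\int_X f_\psi\,d\nu=0$.
\end{proof}

For $\theta=\emptyset$, the function \eqref{average} is the constant $\E(b)(gP)\int\psi$. This gives the following averaging principle, of the kind used in \cite{AK20}.

\begin{cor}\label{unit}
A norm closed $\Gamma$-invariant subspace $\V\subset\B$ with $\E(\V)\ne0$ contains $1$.
\end{cor}

We can now determine the commutative part of an invariant subalgebra. The following is the $C^*$-counterpart of the inclusion $\E(\mathcal M)\subset\mathcal M$ proved in \cite[Section~5]{AH24}. For $\A\subset C(X)$ it is Dani's theorem.

\begin{theorem}\label{expectation}
Let $\A\subset\B$ be a non-zero $\Gamma$-invariant $C^*$-subalgebra. There is a parabolic subgroup $P\le Q\le G$ with
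\[\E(\A)=\A\cap C(X)=C(G/Q).\]
\end{theorem}

\begin{proof}
Since $\E$ is faithful, Corollary~\ref{unit} gives $1\in\A$. Let
\[\A_0=\{f\in C(X):\ f\circ y\in\A\text{ for all }y\in G\}.\]
This is a unital $G$-invariant $C^*$-subalgebra of $C(X)$. By the Stone--Weierstrass theorem and \ref{G2}, $\A_0=C(G/Q)$ for some $Q=P_\theta$. We have $\A_0\subset\A\cap C(X)\subset\E(\A)$, so it remains to prove that $\E(a)\in C(G/Q)$ for every $a\in\A$.

Let $\alpha\in\theta$ and $g\in G$. As $\rank(G)\ge2$, the set $\{\alpha\}$ is a proper subset of $\Delta$. By Proposition~\ref{weaklimit}, the functions
\[f_\psi(x)=\int_G\psi(h)\,\E(a)\big(g\,r_\alpha(hx)\big)\,dh,\qquad\psi\in C_c(G),\]
belong to $\A$. By \eqref{translate}, they belong to $\A_0$. Since $P_\alpha\subset Q$, each of them is constant on $F_\alpha$.

For $x\in F_\alpha$, the map $h\mapsto r_\alpha(hx)$ is continuous near $e$, and its value at $e$ is $x$. So $f_\psi(x)\to\E(a)(gx)$ as $\psi$ runs through an approximate identity. Hence $\E(a)$ is constant on $gF_\alpha$. As $g$ was arbitrary, $\E(a)$ is right $P_\alpha$-invariant as a function on $G$. This holds for all $\alpha\in\theta$, so $\E(a)$ is right $Q$-invariant by \ref{G2}.
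\end{proof}

If $\A$ contains $C_r^*(\Gamma)$, then $\widehat a(s)=\E(a\lambda(s)^*)\in\E(\A)$ for all $a\in\A$. So Theorem~\ref{expectation} already proves Theorem~\ref{main} for intermediate algebras.

\section{Correspondence of invariant algebras and normal subgroups}\label{sec:correspondence}

We first show that an invariant subalgebra not contained in $C(X)$ is prime and has trivial relative commutant. This needs two lemmas about contractions.

\begin{lemma}\label{separate}
Let $\alpha\in\Delta$, and let $x,x'\in X$ have distinct images in $G/P_{\Delta\setminus\{\alpha\}}$. There is $h\in G$ such that $hx,hx'\in\Omega_\alpha$ and $r_\alpha(hx)\ne r_\alpha(hx')$.
\end{lemma}

\begin{proof}
Write $z\sim z'$ if $r_\alpha(hz)=r_\alpha(hz')$ for almost every $h\in G$. By \eqref{conull}, this is a $G$-invariant equivalence relation on $X$. Its classes are therefore the fibers of some map $X\to G/P_\theta$. Two distinct points of $F_\alpha$ are not equivalent, as we see by taking $h$ near $e$. Hence $\theta\subset\Delta\setminus\{\alpha\}$, and so $x\not\sim x'$.
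\end{proof}

The group $\Gamma$ may satisfy mixed identities. The next lemma rules out the short ones that could interfere with our argument.

\begin{lemma}\label{words}
Let $\alpha\in\Delta$ and $u\in\Gamma\setminus\{e\}$. For almost every $(g,h)\in G\times G$, every $(\alpha,g,h)$-contraction $(\gamma_n)$ has the following property. For each $(p,v,q)\in\Gamma^3$ other than $(e,u,e)$,
\[p\,\gamma_nv\gamma_n^{-1}\,q\ne\gamma_nu\gamma_n^{-1}\quad\text{for all large }n.\]
\end{lemma}

\begin{proof}
There are countably many triples, so we fix one. We project everything to $G_1$ and keep the same notation. By Lemma~\ref{lattice}(i), we still have $u\ne e$ and $(p,v,q)\ne(e,u,e)$.

Suppose that
\begin{equation}\label{identity}
p\,svs^{-1}\,q=sus^{-1}\quad\text{for all }s\in G_1.
\end{equation}
Write $[s,u]=sus^{-1}u^{-1}$. Multiplying \eqref{identity} at $ws$ by the inverse of \eqref{identity} at $w$, we get
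\[pw[s,v]w^{-1}p^{-1}=w[s,u]w^{-1},\qquad s,w\in G_1.\]
The case $w=e$ reads $[s,v]=p^{-1}[s,u]p$. Substituting this, we see that $w^{-1}pwp^{-1}$ commutes with every $[s,u]$. The elements $[s,u]$, $s\in G_1$, generate a non-trivial normal subgroup, which is $G_1$. So $w^{-1}pwp^{-1}=e$ for all $w$, and $p=e$. Now \eqref{identity} says that $q=s(v^{-1}u)s^{-1}$ for all $s$. Hence $v=u$ and $q=e$, a contradiction.

Therefore some matrix entry $\Phi(s)$ of $\Ad(psvs^{-1}q)-\Ad(sus^{-1})$ is a polynomial on $G_1$ that does not vanish identically. By \ref{G4}, $\Ad(t_\alpha)$ is diagonalizable and its eigenvalues are integer powers of $c_1$. So there is a finite expansion
\[\Phi(gt_\alpha^mh)=\sum_{j\le N}c_1^{jm}\,\Phi_j(g,h),\qquad m\in\mathbb Z,\]
where the $\Phi_j$ are polynomials on $G_1\times G_1$ and $\Phi_N$ does not vanish identically. By \ref{G1}, $\Phi_N(g,h)\ne0$ for almost every $(g,h)$. For such a pair and any contraction $\gamma_n=g_nt_\alpha^{m_n}h_n$, we have $c_1^{-Nm_n}\Phi(\gamma_n)\to\Phi_N(g,h)$. Thus $\Phi(\gamma_n)\ne0$ for large $n$.
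\end{proof}

\begin{prop}\label{panel}
Let $a\in\B\setminus C(X)$. Let $b_1,\dots,b_l,b'_1,\dots,b'_l\in\B$ satisfy
\[\sum_jb_j\,(s.a)\,b'_j=0\quad\text{for all }s\in\Gamma.\]
Then $\sum_j\E(b_j)(z)\,\E(b'_j)(z')=0$ whenever $z$ and $z'$ lie in a common panel.
\end{prop}

\begin{proof}
Denote the last sum by $\Theta(z,z')$, and fix $\alpha\in\Delta$. Choose $u\ne e$ with $\widehat a(u)\ne0$. By Lemma~\ref{lattice}(ii), there is $x\in X$ such that $\widehat a(u)(x)\ne0$ and the points $x$ and $x'=u^{-1}x$ have distinct images in $G/P_{\Delta\setminus\{\alpha\}}$. Let $\mathcal O$ be the open set of pairs $(g,h)\in G\times G$ with $hx,hx'\in\Omega_\alpha$.

Take $(g,h)\in\mathcal O$ as in Lemma~\ref{words}, and an $(\alpha,g,h)$-contraction $(\gamma_n)$. Then
\[\gamma_nx\to z:=g\,r_\alpha(hx),\qquad\gamma_nx'\to z':=g\,r_\alpha(hx').\]
Define trilinear forms on $\B$, of norm at most one, by
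\[\Psi_n(b,c,b')=\E\big(b\,(\gamma_n.c)\,b'\,\lambda(\gamma_nu\gamma_n^{-1})^*\big)(\gamma_nx).\]
Consider monomials $b=f_1\lambda(p)$, $c=f_2\lambda(v)$ and $b'=f_3\lambda(q)$. If $(p,v,q)\ne(e,u,e)$, then $\Psi_n(b,c,b')=0$ for large $n$, by Lemma~\ref{words}. If $(p,v,q)=(e,u,e)$, then
\[\Psi_n(b,c,b')=f_1(\gamma_nx)\,f_2(x)\,f_3(\gamma_nx').\]
By density, we conclude that
\[\lim_n\Psi_n(b,c,b')=\E(b)(z)\;\widehat c(u)(x)\;\E(b')(z')\qquad(b,c,b'\in\B).\]
By hypothesis $\sum_j\Psi_n(b_j,a,b'_j)=0$. As $\widehat a(u)(x)\ne0$, we get $\Theta(z,z')=0$.

The continuous function $(g,h)\mapsto\Theta(g\,r_\alpha(hx),g\,r_\alpha(hx'))$ thus vanishes almost everywhere on $\mathcal O$, hence everywhere on $\mathcal O$. Fix $h$ as in Lemma~\ref{separate} and let $g$ vary. It follows that $\Theta$ vanishes on every pair of distinct points in a common $\alpha$-panel. Panels have no isolated points, so the case $z=z'$ follows by continuity.
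\end{proof}

\begin{prop}\label{prime}
Let $\A\subset\B$ be a $\Gamma$-invariant $C^*$-subalgebra which is not contained in $C(X)$. Then $\A'\cap\B=\CC$, and $\A$ is prime.
\end{prop}

\begin{proof}
Fix $a\in\A\setminus C(X)$. Let $b\in\A'\cap\B$ and $p\in\Gamma$. For all $s\in\Gamma$,
\[1\cdot(s.a)\cdot b\lambda(p)^*-b\cdot(s.a)\cdot\lambda(p)^*=0.\]
By Proposition~\ref{panel}, $\widehat b(p)(z')=\delta_{p,e}\,\E(b)(z)$ for $z,z'$ in a common panel. So $\widehat b(p)=0$ for $p\ne e$, and $\E(b)$ is constant on every panel. The $P_\alpha$ generate $G$, so $b$ is a scalar.

Next, let $I\subset\A$ be a non-zero ideal, and let $I^\perp=\{c\in\A:Ic=0\}$, which is also an ideal. To prove that $\A$ is prime, we show that $I^\perp=0$. Consider the open sets
\[W=\bigcup_{b\in I}\{x:\E(b)(x)\ne0\},\qquad W'=\bigcup_{c\in I^\perp}\{x:\E(c)(x)\ne0\}.\]
The set $W$ is non-empty because $\E$ is faithful. We have $b(s.a)c=0$ for $b\in I$, $c\in I^\perp$ and $s\in\Gamma$. So by Proposition~\ref{panel},
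\begin{equation}\label{nopanel}
\text{no panel meets both } W \text{ and } W'.
\end{equation}

Let $Q$ be given by Theorem~\ref{expectation}. Then $W$ is the preimage of a subset of $G/Q$. So is $\overline W$, since the projection is open. If $f\in C(G/Q)\subset\A$ vanishes on $W$, then $\E(f^*b^*bf)=|f|^2\E(b^*b)=0$ for all $b\in I$, and hence $f\in I^\perp$. It follows that $X\setminus\overline W\subset W'$.

By \eqref{nopanel}, every panel that meets $W$ is therefore contained in $\overline W$. Viewing $W$ as a right $P$-invariant subset of $G$, this says that $WP_\alpha\subset\overline W$ for all $\alpha\in\Delta$. Then also $\overline WP_\alpha\subset\overline W$. The $P_\alpha$ generate $G$, so $W$ is dense. By \eqref{nopanel}, the open set $W'$ is disjoint from $W$, so it is empty. As $\E$ is faithful, $I^\perp=0$.
\end{proof}

It remains to produce group elements inside $\A$. This step does not involve semisimple groups, and we state it in general.

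\begin{prop}\label{unitaries}
Let $\Lambda$ be a finitely generated group acting on a compact metrizable space $Y$, and put $\mathcal C=C(Y)\rtimes_r\Lambda$. Assume that
\begin{enumerate}
\item[$(*)$] every norm closed $\Lambda$-invariant subspace $\V\subset\mathcal C$ with $\E(\V)\ne0$ contains $1$.
\end{enumerate}
Let $\A\subset\mathcal C$ be a non-zero prime $\Lambda$-invariant $C^*$-subalgebra such that $\A'\cap\mathcal C=\CC$ and $\supp(\A)$ generates $\Lambda$. Then $\A$ is simple and contains $\lambda(\Lambda)$.
\end{prop}

\begin{proof}
The algebra $\A$ is separable. By $(*)$ and the faithfulness of $\E$, it contains $1$, and its only $\Lambda$-invariant ideals are $0$ and $\A$. For $u\in\Lambda$, let $\sigma_u$ be the automorphism $a\mapsto u.a$ of $\A$.

\step{1} \emph{If $u\in\supp(\A)$, then $\sigma_u$ fails Kishimoto's condition.}
Let $\V$ be the set of $b\in\mathcal C$ such that
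\[\inf\{\|yby\|:\ y\in H_+,\ \|y\|=1\}=0\]
for every non-zero hereditary $C^*$-subalgebra $H\subset\A$. It is norm closed, $\Lambda$-invariant and stable under scalar multiplication.

It is also stable under addition, as observed in \cite[Section~4]{KM21}. Indeed, let $b,b'\in\V$, let $H$ be given, and let $0<\epsilon<1$. Choose $y\in H_+$ of norm one with $\|yby\|<\epsilon$. Let $H'\subset H$ be the hereditary subalgebra generated by the non-zero element $(y-1+\epsilon)_+$. Choose $y'\in H'_+$ of norm one with $\|y'b'y'\|<\epsilon$. Then $\|yy'-y'\|\le\epsilon$, and so
\[\|y'(b+b')y'\|\le2\epsilon+2\epsilon\|b\|.\]

Clearly $1\notin\V$, so $\E(\V)=0$ by $(*)$. Suppose that $\sigma_u$ satisfies Kishimoto's condition. Since $\|ya\lambda(u)y\|=\|ya\sigma_u(y)\|$, we get $\A\lambda(u)\subset\V$. Hence $\widehat a(u^{-1})=0$ for all $a\in\A$. As $\supp(\A)$ is symmetric, $u\notin\supp(\A)$.

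\step{2} \emph{$\A$ is simple.}
Since $\Lambda$ is finitely generated, finitely many elements $u_1,\dots,u_l$ of $\supp(\A)$ generate it. By Step-1 and Theorem~\ref{OPK}(i), there are non-zero ideals $J_1,\dots,J_l$ of $\A$ such that $\sigma_{u_j}$ fixes every ideal contained in $J_j$. The ideal $J=J_1\cap\dots\cap J_l$ is non-zero because $\A$ is prime. It is fixed by every $\sigma_{u_j}$, so it is $\Lambda$-invariant. Thus $J=\A$, and $J_j=\A$ for all $j$. But then every ideal of $\A$ is $\Lambda$-invariant, so $\A$ is simple.

\step{3} \emph{$\lambda(\Lambda)\subset\A$.}
By Theorem~\ref{OPK}(ii), $\sigma_{u_j}=\Ad w_j$ for a unitary $w_j\in\A$. Then $w_j^*\lambda(u_j)\in\A'\cap\mathcal C=\CC$. Hence $\lambda(u_j)\in\A$ for every $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $Q$ be given by Theorem~\ref{expectation}. Let $\Lambda$ be the subgroup generated by $\supp(\A)$, which is normal in $\Gamma$. If $\Lambda=\{e\}$, then $\A=\E(\A)=C(G/Q)$.

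Suppose that $\Lambda\ne\{e\}$. Then $\Lambda$ has finite index in $\Gamma$, so it is a higher rank lattice and is finitely generated. Corollary~\ref{unit}, applied to $\Lambda$, shows that $C(X)\rtimes_r\Lambda$ satisfies $(*)$. This algebra contains $\A$, because $\supp(\A)\subset\Lambda$. By Proposition~\ref{prime}, $\A$ is prime and has trivial relative commutant. Proposition~\ref{unitaries} now shows that $\A$ is simple and contains $\lambda(\Lambda)$.

Since $\A$ also contains $C(G/Q)$, it contains $C(G/Q)\rtimes_r\Lambda$. For $a\in\A$ and $s\in\Lambda$, we have
\[\widehat a(s)=\E(a\lambda(s)^*)\in\E(\A)=C(G/Q).\]
Hence $\A\subset\F(Q,\Lambda)$. Finally, the two inclusions in the theorem force $\E(\A)=C(G/Q)$ and $\supp(\A)=\Lambda$, which gives uniqueness.
\end{proof}

\begin{remark}
When $Y$ is a point, $(*)$ holds for every $C^*$-simple group by Powers averaging \cite{Haa16,Ken20}. A weakly dense $C^*$-subalgebra of the factor $L(\Lambda)$ is prime, has trivial relative commutant, and has full support. So Proposition~\ref{unitaries} also shows the following. If $\Lambda$ is any finitely generated $C^*$-simple group, then no proper invariant $C^*$-subalgebra of $C_r^*(\Lambda)$ is weakly dense in $L(\Lambda)$.
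\end{remark}

\section{Towards equality}

We now compare the two bounds in Theorem~\ref{main}, starting with some notions from \cite{HK94}. For a locally compact group $Q$, let $M_0A(Q)$ be the space of continuous functions $\varphi$ on $Q$ for which the kernel $\varphi(yz^{-1})$ is a bounded Schur multiplier. The multiplier norm is denoted by $\|\varphi\|_{cb}$, and it is invariant under left and right translations. This is a dual Banach space, whose predual is the norm closure of $L^1(Q)$ in $M_0A(Q)^*$. The group $Q$ has the AP if the constant function $1$ is a weak$^*$ limit of compactly supported functions in the Fourier algebra of $Q$.

\begin{example}\label{APexample}
Amenable groups have the AP, and so do simple groups of rank one over local fields \cite{CH89,Szw91}. The AP is stable under extensions \cite[Theorem~1.15]{HK94}. Therefore $P_\theta$ has the AP whenever the simple factors of its Levi subgroup have rank at most one. This covers $P$ and every $P_\alpha$. If all the $G_i$ have rank one, it covers every $P_\theta$.
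\end{example}

The next proposition adapts the multiplier argument of \cite[Proposition~3.4]{Suz17}. We transfer multipliers from $Q$ to $\B$ through the cocycle of the action on $G/Q$.

\begin{prop}\label{AP}
If $P\le Q\le G$ has the AP, then $\F(Q,\Lambda)=C(G/Q)\rtimes_r\Lambda$ for every $\Lambda\triangleleft\Gamma$.
\end{prop}

\begin{proof}
Let $K$ be as in \ref{G1} and put $M=K\cap Q$. Fix a probability density $\rho\in C_c(Q)$. For $\varphi\in M_0A(Q)$, put
\[\varphi^\sharp(z)=\int_M\int_M\int_Q\rho(y)\,\varphi(ymzm')\,dy\,dm\,dm',\qquad z\in Q,\]
where $M$ carries its Haar probability measure. This function is continuous and $M$-bi-invariant, and $\|\varphi^\sharp\|_{cb}\le\|\varphi\|_{cb}$. For $s\in\Gamma$ and $k\in K$, choose $k'\in K$ with $s^{-1}kQ=k'Q$, and set
\[\varphi_s(kQ)=\varphi^\sharp(k^{-1}sk').\]
By bi-invariance this is a well defined function on $G/Q$, and it is continuous since $K$ is compact. If $\varphi$ has compact support, then $\varphi_s=0$ for all but finitely many $s$, since $\Gamma$ is discrete.

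Define $T_\varphi(f\lambda(s))=\varphi_sf\lambda(s)$ on monomials and extend linearly. Let $x=kP$ with $k\in K$. For $p\in\Gamma$, write $pk=k_pz_p$ with $k_p\in K$ and $z_p\in P$. Then
\[\varphi_{pq^{-1}}(px)=\varphi^\sharp(k_p^{-1}pq^{-1}k_q)=\varphi^\sharp(z_pz_q^{-1}).\]
By \eqref{matrix}, $\pi_x(T_\varphi b)$ is the Schur product of $\pi_x(b)$ with this kernel. Hence $T_\varphi$ extends to $\B$ with $\|T_\varphi\|\le\|\varphi\|_{cb}$. It multiplies the $s$-th Fourier coefficient by $\varphi_s$, and $T_1$ is the identity.

For $b\in\B$ and $\omega\in\B^*$, the functional $\varphi\mapsto\omega(T_\varphi b)$ on $M_0A(Q)$ has norm at most $\|\omega\|\|b\|$. If $b$ is a monomial, this functional integrates $\varphi^\sharp$ against a finite measure on $Q$. It therefore integrates $\varphi$ against the convolution of $\rho$ with a finite measure, which is an element of $L^1(Q)$. By the norm bound and density, the functional is weak$^*$ continuous for every $b\in\B$.

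Let $\varphi^{(j)}\to1$ weak$^*$, where each $\varphi^{(j)}$ has compact support. Then $T_{\varphi^{(j)}}b\to b$ weakly in $\B$. If $b\in\F(Q,\Lambda)$, then
\[T_{\varphi^{(j)}}b=\sum_{s\in\Lambda}\varphi^{(j)}_s\,\widehat b(s)\,\lambda(s)\]
is a finite sum which lies in $C(G/Q)\rtimes_r\Lambda$. This subspace is norm closed, hence weakly closed, so it contains $b$. The reverse inclusion is clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equality}]
(i) Here $Q=G$. An element of $C_r^*(\Gamma)$ whose Fourier coefficients vanish outside $\Lambda$ equals its image under the conditional expectation onto $C_r^*(\Lambda)$. So $\A=C_r^*(\Lambda)$.

(ii) This follows from Theorem~\ref{main}, Proposition~\ref{AP} and Example~\ref{APexample}.

For the last statement, note that $\Gamma\curvearrowright X$ is minimal, by Lemma~\ref{lattice}(iii) and \eqref{limit} with $\theta=\emptyset$. Fix $x\in X$. By \eqref{matrix}, $\pi_x$ is faithful and $\pi_x(\F(G,\Gamma))=\pi_x(\B)\cap L(\Gamma)$. In particular, $\F(G,\Gamma)$ is a $\Gamma$-invariant $C^*$-algebra. The action is also topologically amenable, because $P$ is amenable. For such actions, Houdayer and Le Bars \cite[Section~1]{HLB26} showed that
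\[\pi_x(\B)\cap L(\Gamma)=C_u^*(\Gamma)\cap L(\Gamma).\]
Thus $\Gamma$ has the ITAP if and only if $\F(G,\Gamma)=C_r^*(\Gamma)$.

If the equality holds for every $\A$, we take $\A=\F(G,\Gamma)$ and obtain the ITAP. Conversely, assume the ITAP and $\rank(G)=2$. If $Q\ne G$, then (ii) applies. If $Q=G$, then $\A\subset\F(G,\Gamma)=C_r^*(\Gamma)$ and (i) applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rank}]
Let $C_r^*(\Gamma)\subset\A\subsetneq\B$, and let $Q$ be given by Theorem~\ref{main}. Then $Q\ne P$, so $Q$ contains some $P_\alpha$. By Proposition~\ref{AP} and Example~\ref{APexample},
\[\A\subset\F(P_\alpha,\Gamma)=C(G/P_\alpha)\rtimes_r\Gamma.\]
Applying $\E$ shows that the algebras $C(G/P_\alpha)\rtimes_r\Gamma$, $\alpha\in\Delta$, are proper and pairwise incomparable. So they are exactly the maximal ones, and there are $\rank(G)$ of them.

For any $\Gamma$-von Neumann algebra $\mathcal N$, the crossed product $\mathcal N\rtimes\Gamma$ is the fixed point algebra of the diagonal action on $\mathcal N\,\overline\otimes\,\mathbb B(\ell^2(\Gamma))$. It follows that $\F(Q,\Gamma)\subset L^\infty(G/Q)\rtimes\Gamma$ inside $L^\infty(G/P)\rtimes\Gamma$. By Theorem~\ref{main}, the weak closure of $\A$ is therefore $L^\infty(G/Q)\rtimes\Gamma$. If $\A$ were nuclear, this algebra would be injective, and $\Gamma\curvearrowright G/Q$ would be Zimmer amenable \cite{AD79}. Then $Q$ would be amenable \cite[Section~4.3]{Zim84}, which is false since $Q\ne P$.
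\end{proof}

\begin{remark}
Theorem~\ref{main} reduces the $C^*$-algebraic form of the conjecture in \cite{AH24} to the finitely many equalities
\[\F(Q,\Gamma)=C(G/Q)\rtimes_r\Gamma,\]
where the Levi subgroup of $Q$ has a simple factor of rank at least two. For $\mathrm{SL}_3(\mathbb Z)$ there is only one, and it is the ITAP. We do not know whether these equalities hold.
\end{remark}

\end{document}
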